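\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}\newcommand{\cJ}{\mathcal J}\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newtheorem{main}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}{Theorem}\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}\newtheorem{defn}{Definition}

\begin{document}
\title[Fourier series near $L^1$]{Pointwise convergence of Fourier series near $L^1$:\\
an exact lacunary criterion and two conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
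We characterize the integrable functions all of whose rearrangements have almost everywhere convergent lacunary Fourier sums. The condition is that an explicit entropy sum be finite. When it fails, some rearrangement diverges everywhere along any prescribed sequence. This completes Lie's classification and gives exact criteria for Lorentz, Orlicz and general rearrangement invariant spaces. For the full sequence of partial sums, the method gives everywhere divergence in every class $o(L\sqrt{\log L\,\log\log\log L})$, and almost everywhere growth at every rate $o(\sqrt{\log n\,\log\log\log n})$ for a suitable integrable function. These results disprove Lie's $L\sqrt{\log L}$ conjecture and Konyagin's $o(\sqrt{\log n})$ conjecture.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical background}
Let $S_nf$ be the $n$th partial Fourier sum of a function on $\T=\R/\Z$. These sums can diverge almost everywhere for $f\in L^1$ (Kolmogorov \cite{Kol}), and they converge almost everywhere for $f\in L^p$, $p>1$ (Carleson \cite{Ca}, Hunt \cite{Hu}). Write $L\psi(L)$ for the class of integrable $f$ with $\int|f|\psi(|f|)<\infty$. Between the two cases the following is known.
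\begin{itemize}
\item \emph{Convergence.} Antonov \cite{An} proved it in $L\log L\log\log\log L$. A recent preprint \cite{OA} obtains it in $L\log L$.
\item \emph{Divergence.} Konyagin \cite{K1} found everywhere divergent series in $L\psi(L)$ for $\psi(u)=o(\sqrt{\log u/\log\log u})$. The range $\psi(u)=o(\sqrt{\log u})$ was reached by Bochkarev \cite{Bo} for the Walsh system and by Gabdullin \cite{Ga} for the trigonometric system. Gabdullin also shows that the partial sums of an integrable function can grow everywhere at any rate $o(\sqrt{\log n})$.
\end{itemize}

\subsection{The problems and their context}
Throughout, $\log=\log_2$, $e(t)=e^{2\pi it}$, and $H$ is the conjugate function operator, with kernel $\cot\pi t$. Given an increasing sequence $\{n_k\}$ of positive integers, put
\[
S^*f=\sup_k|S_{n_k}f|,\qquad C_{lac}f=\sup_k\big|H\big(e(-n_k\,\cdot)f\big)\big|.
\]
The sequence is \emph{lacunary} if $\liminf n_{k+1}/n_k>1$.

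\begin{defn}[\cite{L2}]
A rearrangement invariant (r.i.) quasi-Banach space $Z\subset L^1$ is a $\cC_L$-space if $C_{lac}$ maps $Z$ boundedly into $L^{1,\infty}$ for every lacunary sequence.
\end{defn}

Open Problem B of \cite{L2} asks for the Lorentz $\cC_L$-spaces, for the largest of them if it exists, and for a criterion valid for all r.i.\ spaces. On the positive side we shall use one known result.

\begin{thmA}[Lie \cite{L1}; see also {\cite[Theorem 1]{L2}}]
For a lacunary sequence and bounded $f$,
\begin{equation}\label{lie}
\|S^*f\|_{1,\infty}\lesssim\|f\|_1\log\log\big(10+\|f\|_\infty/\|f\|_1\big).
\end{equation}
Moreover $\|C_{lac}f\|_{1,\infty}\lesssim\|f\|_{\cW}$, where $\cW$ is the r.i.\ quasi-Banach space with quasinorm
\[
\|f\|_{\cW}=\inf\sum_{j\ge1}(1+\log j)\,\|f_j\|_1\log\log\frac{4\|f_j\|_\infty}{\|f_j\|_1}.
\]
The infimum runs over the almost everywhere absolutely convergent expansions $f=\sum f_j$ into bounded functions.
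\end{thmA}

Let $\varphi_0(t)=t\log\log\frac1t\log\log\log\log\frac1t$ for small $t$. Di Plinio \cite{DP} showed that the Lorentz space $\Lambda_{\varphi_0}$ lies in $\cW$. Going beyond Konyagin's example \cite{K2}, Lie \cite{L2} proved that $\Lambda_\varphi$ is not a $\cC_L$-space if $\varphi/\varphi_0\to0$ at the origin. His classification gives no criterion when $\liminf\varphi/\varphi_0=0<\limsup\varphi/\varphi_0$. Its part on r.i.\ Banach spaces is exact only under a monotonicity assumption.

For the full sequence, two conjectures place the threshold at the square root of the logarithm.

\begin{conj}[Lie {\cite[Conjecture 1]{L3}}]
The Carleson operator maps $L\sqrt{\log L}$ into $L^{1,\infty}$.
\end{conj}

\begin{conj}[Konyagin {\cite[Conjecture 2.3]{K3}}; see \cite{Ga}]
If $f\in L^1$, then $S_nf=o(\sqrt{\log n})$ almost everywhere.
\end{conj}

\subsection{Main results}
For $p\in\{1,\frac12\}$ define
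\[
\eta_p(s)=s\log^p(2+1/s),\qquad
\Theta_j=\begin{cases}T_j:=2^{2^{2^j}}&\text{if }p=1,\\ 2^{2^j}&\text{if }p=\frac12,\end{cases}
\]
with $\eta_p(0)=0$. The function $\eta_p$ is increasing and subadditive. Put
\[
\mu_j(f)=\int_{\{\Theta_j\le|f|<\Theta_{j+1}\}}|f|,\qquad
\cE_p(f)=\sum_{j\ge1}\eta_p\big(2^{pj}\mu_j(f)\big).
\]
A \emph{rearrangement} of a real function is a real function with the same distribution.

\begin{main}\label{M1}
Let $f\in L^1(\T)$.

i) If $\cE_1(f)<\infty$, then $S_{n_k}f\to f$ almost everywhere for every lacunary sequence.

ii) If $f$ is real and $\cE_1(f)=\infty$, then for every increasing sequence $\{n_k\}$ there is a rearrangement $g$ of $f$ with $\sup_k|S_{n_k}g(t)|=\infty$ for all $t\in\T$.
\end{main}

Part i) is a short consequence of \eqref{lie}. Part ii) is new, and it yields a complete solution of Open Problem B.

\begin{cor}[All r.i.\ spaces]\label{C1}
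We have $\cW=\{f:\cE_1(f)<\infty\}$. For an r.i.\ quasi-Banach space $Z\subset L^1$ and any one lacunary sequence, the following are equivalent:

a) $Z\subset\cW$;

b) $Z$ is a $\cC_L$-space;

c) $C_{lac}:Z\to L^{1,\infty}$ is bounded for the given sequence;

d) $S_{n_k}f\to f$ almost everywhere for all $f\in Z$.
\end{cor}

\begin{cor}[Explicit criteria]\label{C2}
Let $\psi$ be positive and nondecreasing. Put $\varphi(t)=t\psi(1/t)$ and $\omega_j=2^{-j}\psi(T_j)$.

i) We have $L\psi(L)\subset\cW$ if and only if
\begin{equation}\label{crit}
\sum_j2^{-C\omega_j}<\infty\quad\text{for some }C>0.
\end{equation}

ii) If $\varphi$ is concave and nondecreasing, then $\Lambda_\varphi$ is a $\cC_L$-space if and only if \eqref{crit} holds.

iii) If $\varphi$ is quasi-concave, then all r.i.\ Banach spaces with fundamental function $\varphi$ are $\cC_L$-spaces if and only if $\sum_j\eta_1(1/\omega_j)<\infty$.

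iv) Every Lorentz $\cC_L$-space is strictly contained in another one.
\end{cor}

The space $\Lambda_{\varphi_0}$ corresponds to $\omega_j\approx\log j$. Thus \eqref{crit} recovers the two decided cases of \cite[Main Theorem 2, part 1]{L2} and settles the third. Section \ref{walsh} gives a Walsh version of Main Theorem \ref{M1}, which answers Open Problem II of \cite{L2}.

We turn to the full sequence.

\begin{main}\label{M2}
Let $n_{k+1}/n_k\to1$, for example $n_k=k$. If $f\in L^1$ is real and $\cE_{1/2}(f)=\infty$, then some rearrangement $g$ of $f$ satisfies $\sup_k|S_{n_k}g(t)|=\infty$ for all $t\in\T$. In particular, $L\psi(L)$ contains such a function $g\ge0$ whenever $\psi$ is positive, nondecreasing and
\[
\psi(u)=o\big(\sqrt{\log u\,\log\log\log u}\,\big).
\]
\end{main}

\begin{main}\label{M3}
If $0<\psi(n)=o(\sqrt{\log n\,\log\log\log n}\,)$, then there is a nonnegative $f\in L^1$ with
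\[
\limsup_{n\to\infty}|S_nf(t)|/\psi(n)=\infty\quad\text{for almost every }t.
\]
\end{main}

Taking $\psi=\sqrt{\log}$ in these two theorems gives the following.

\begin{cor}
Conjectures 1 and 2 are false.
\end{cor}

\subsection{The underlying idea}
We start from a \emph{seed}. This is a finite family of bounded functions, one of which has a large conjugate function at each of many points. Stacking $m$ copies of a seed gives a \emph{tower}, whose output is $2^l$ times larger on a set of measure about $2^{-l}$, for each $l\le m$. Towers that live at different heights $\Theta_j$ can be made independent, and one frequency can serve all of them. Their outputs then add up as independent heavy-tailed random variables, and the sum concentrates near its mean.

The gain depends on the cost of stacking. For lacunary sums it is almost free, and one gains the factor $m$. For the full sequence the $m$ copies must share the available height, and one gains $\sqrt m$. These are the two exponents $p$.

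\subsection{Remarks}
The idea of embedded towers with independent tails is due to Lie \cite{L2}, who realizes it by configurations of tiles. The closest predecessor of Main Theorem \ref{M1} is \cite[Theorem 3]{L2}. It states, with an outline of proof, that the $\cW$-bound is attained for $n_k=2^k$ by certain step functions. Our proof uses no tiles and none of the lower bounds in \cite{L2}.

Our second seed is a product form of the mechanism of \cite{Ga}, and the rate $\sqrt{\log}$ that it gives by itself is Gabdullin's. The passage to a torus with ordered dual is a classical device, used for instance by Bourgain \cite{Bou}. The logarithm in Section \ref{except} comes from Kahane and Katznelson \cite{KK}, and the summation of weak type bounds from Stein and Weiss \cite{SW}. Lorentz subspaces of spaces like $\cW$ are studied in \cite{CMR,Mo}.

Sections \ref{overview}--\ref{input} contain the basic construction, and Section \ref{except} turns it into a rearrangement. Sections \ref{proofs} and \ref{growth} prove the results above.

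\section{Overview of the counterexamples}\label{overview}

Main Theorems \ref{M1} and \ref{M2} rest on one finite statement.

\begin{prop}\label{key}
Let $p=1$ and let $\{n_k\}$ be any increasing sequence, or let $p=\frac12$ and $n_{k+1}/n_k\to1$. Suppose that $\mu_j^*\ge0$ and $\sum_j\eta_p(2^{pj}\mu_j^*)=\infty$. For all $M,\eps,j_0>0$ there are a finite set $\cJ$ of integers $j\ge j_0$ and trigonometric polynomials $h_j$ such that
\[
0\le h_j\le\Theta_{j-1},\qquad\int h_j\le\mu_j^*,\qquad
\Big|\Big\{S^*\Big(\sum_{j\in\cJ}h_j\Big)\le M\Big\}\Big|<\eps.
\]
\end{prop}

The $h_j$ will be restrictions to a closed line of functions on a torus $X\times Z$. The slow variables $X$ carry the towers. The fast variables $Z$ carry the frequencies at which the Fourier series is cut.

\section{Reduction to a model on a torus}

Order $\Z^d$ by declaring $k>0$ when its last nonzero coordinate is positive. On $L^2(\T^d)$ let $\cH$ be the multiplier $-i\operatorname{sgn}k$. For $\nu>0$ let $\bS_\nu$ be the projection onto the frequencies $-\nu\le k\le\nu$.

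The operator $\cH$ is a contraction. It preserves real functions, annihilates constants, and equals $H$ when $d=1$. If the variables of $v$ come after those of $u$, then
\begin{equation}\label{prod}
\cH(u\otimes v)=u\otimes\cH v+(\cH u)\int v.
\end{equation}

\begin{lem}\label{transfer}
Let $\Phi$ be a trigonometric polynomial with spectrum in the box $\{|k_i|\le D_i\}\subset\Z^d$. Let the positive integers $\Lambda_i$ satisfy $\Lambda_i>2\sum_{l<i}D_l\Lambda_l$, and put $h_\tau(t)=\Phi(\tau+t\Lambda)$ for $\tau\in\T^d$. Then $\int h_\tau=\int\Phi$, and
\[
S_{\nu\cdot\Lambda}h_\tau(t)=\bS_\nu\Phi(\tau+t\Lambda)
\]
for every positive $\nu$ in the box. For every measurable $E\subset\T^d$ there is $\tau$ with $|\{t:\tau+t\Lambda\in E\}|\le|E|$.
\end{lem}

\begin{proof}
The map $k\mapsto k\cdot\Lambda$ is strictly increasing on the box, which gives the identities. For the last claim, average over $\tau$.
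\end{proof}

Apply Kolmogorov's weak type inequality for $S_n$ to $h_\tau$ and average over $\tau$. By density we obtain, for all $\Phi\in L^2$ and with an absolute constant,
\begin{equation}\label{weak}
|\{|\bS_\nu\Phi|>\lambda\}|\le C\|\Phi\|_1/\lambda.
\end{equation}

In an expression such as $\cH G_{\nu(x)}(x)$, the operator is applied with the index fixed, and the index is substituted afterwards.

\begin{lem}\label{cut}
Let $\Phi$ be real and bounded on a product of tori $X\times Z$, with $\|\Phi\|_1\le1$. Put $G_\nu(x)=\int\Phi(x,z)e(-\nu\cdot z)\,dz$. Let $x\mapsto\nu(x)$ be measurable with finitely many values, all positive, and suppose that $G_\nu$ is real for these values. If $0<\delta<1$, then outside a set of measure $C\delta$,
\[
|\bS_{(0,\nu(x))}\Phi(x,z)|\ge\delta\,|\cH G_{\nu(x)}(x)|-3/\delta.
\]
\end{lem}

\begin{proof}
The projection $\bS_{(0,\nu)}$ keeps the nonpositive frequencies of $G_\nu$ and the nonnegative frequencies of $G_{-\nu}=G_\nu$. Hence
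\begin{align*}
\bS_{(0,\nu)}\Phi(x,z)={}&\sin(2\pi\nu\cdot z)\,\cH G_\nu(x)+\bS_\nu[\Phi(x,\cdot)](z)\\
&-\cos(2\pi\nu\cdot z)\Big(G_\nu(x)-\int G_\nu\Big).
\end{align*}
Take $\nu=\nu(x)$. The sine has modulus at least $\delta$ outside a set of measure $\delta$. Applying \eqref{weak} for each $x$ and integrating, we see that the second term is at most $1/\delta$ in modulus outside a set of measure $C\delta$. The third is at most $\|\Phi(x,\cdot)\|_1+1$, and hence at most $2/\delta$ outside a set of measure $\delta$.
\end{proof}

We write $\kappa_D$ for the Fej\'er kernel of order $D$. Thus $\widehat{\kappa_D}(k)=(1-|k|/D)_+$ and $0\le\kappa_D\le D$.

\section{Main definitions and two examples}

\begin{defn}
A \emph{seed of strength $K$} consists of a torus $Y$, a finite set $A$, measurable functions $F_\alpha:Y\to[-1,1]$ for $\alpha\in A$, and a measurable map $a:Y\to A$. We require the function $\Delta(y)=\cH F_{a(y)}(y)$ to satisfy
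\[
\Delta\ge0\ \text{ a.e.},\qquad|\{\Delta\ge K\}|\ge\tfrac12.
\]
\end{defn}

\begin{lem}[Few labels]\label{seed1}
For each integer $N\ge1$ there is a seed of strength $N/5$ with $\#A=2^{N+2}$.
\end{lem}

\begin{proof}
Take $Y=\T$, let $A$ consist of $2^{N+2}$ equally spaced points, and let $a(y)$ be a point of $A$ nearest to $y$. Put
\[
F_\alpha(y)=\frac12\sum_{k=1}^{2^N}\frac{\sin2\pi k(\alpha-y)}k.
\]
The classical bound $|\sum_{k\le n}k^{-1}\sin kt|<2$ gives $|F_\alpha|\le1$. Moreover
\[
\Delta(y)=\frac12\sum_{k=1}^{2^N}\frac{\cos2\pi k(y-a(y))}k\ge\frac{N\ln2}{2\sqrt2}\ge\frac N5.\qedhere
\]
\end{proof}

\begin{lem}[Small frequencies]\label{seed2}
For each integer $R\ge32$ there is a seed of strength $R/256$ on $Y=\T^R$ with the following properties.

i) $F_{a(y)}(y)=1$ and $\int F_\alpha\ge0$.

ii) There are probability measures $\sigma_y$ on $\T^R$ and distinct vectors $\nu(\alpha)\in\{1,\dots,2^R\}^R$ such that $F_\alpha(y)=\widehat{\sigma_y}(\nu(\alpha))$.

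iii) The map $y\mapsto\sigma_y$ is constant on the cubes of the grid of side $1/(2R)$.
\end{lem}

\begin{proof}
Let $I_b=[\frac{b-1}{2R},\frac b{2R})$ for $1\le b\le2R$. For $t\in I_b$ put $a(t)=\min(b,R)$. Put $\zeta(t)=2^{-b}$ if $b\le R$, and $\zeta(t)=0$ otherwise. For $1\le a\le R$ define
\[
f_a(t)=\cos\big(2\pi2^a\zeta(t)\big).
\]
The function $1-f_a$ equals $2\sin^2(\pi2^{-u})$ on $I_{a+u}$ for $1\le u\le R-a$, and vanishes elsewhere. In particular $f_{a(t)}(t)=1$. Since $\sum_{u\ge1}2\sin^2(\pi2^{-u})<4$, we also have $\int f_a\ge1-2/R$.

Let $t\in I_a$ with $a<R$. On the support of $1-f_a$ we have $0<s-t<\frac12$. Keeping only the arc $I_{a+1}$, we get
\[
Hf_a(t)=\int(1-f_a(s))\cot\pi(s-t)\,ds\ge\frac1R\cot\frac\pi R\ge\frac14.
\]
For all other $t$ we have $f_{a(t)}=f_R\equiv1$.

Now let $A=\{1,\dots,R\}^R$, $a(y)=(a(y_k))_k$ and $F_\alpha(y)=\prod_kf_{\alpha_k}(y_k)$. Properties i)--iii) hold with
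\[
\nu(\alpha)=(2^{\alpha_k})_k,\qquad
\sigma_y=\bigotimes_k\tfrac12\big(\delta_{\zeta(y_k)}+\delta_{-\zeta(y_k)}\big).
\]
By \eqref{prod} and the inequality $(1-2/R)^R\ge\frac1{16}$,
\[
\Delta(y)=\sum_kHf_{a(y_k)}(y_k)\prod_{i>k}\int f_{a(y_i)}\ge\frac1{64}\#\{k:a(y_k)<R\}.
\]
The last count is binomial, with mean at least $3R/8$ and variance at most $R/4$. It is less than $R/4$ with probability at most $16/R\le\frac12$.
\end{proof}

\section{Towers and multi-towers}\label{towers}

Fix a seed of strength $K$ and an integer $m\ge1$. The \emph{tower of height $m$} lives on the torus $(Y\times\T)^m$, with points $x=(y_1,s_1,\dots,y_m,s_m)$. Its set of labels is $B=\{1,\dots,m\}\times A$. With $\chi=2\cdot\one_{[0,1/2)}$, define
\[
\rho(x)=\prod_{l=1}^m\chi(s_l),\qquad F_{(l,\alpha)}(x)=F_\alpha(y_l).
\]
Let $L(x)$ be the least $l$ with $\chi(s_l)=0$, and let $L(x)=m$ if there is none. Put
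\[
b(x)=(L,a(y_L))\in B,\qquad V(x)=K2^{L-1}\one_{\{\Delta(y_L)\ge K\}}.
\]

\begin{lem}\label{tower}
We have $0\le V\le K2^m$ and $\int V\ge Km/4$. There is $\cR\ge0$ with $\int\cR\le2m$ such that
\[
\cH(\rho F_{b(x)})(x)\ge V(x)-\cR(x)\quad\text{a.e.}
\]
\end{lem}

\begin{proof}
The set $\{L=l\}$ has measure at least $2^{-l}$ and is independent of $y_l$. This gives the claims about $V$.

Fix $l$, and put $u=\prod_{i<l}\chi(s_i)$ and $v=\prod_{i>l}\chi(s_i)$. By \eqref{prod},
\[
\cH(\rho F_{(l,\alpha)})=uF_\alpha(y_l)\chi(s_l)\,\cH v+uF_\alpha(y_l)\,\cH\chi(s_l)+u\,\cH F_\alpha(y_l)+(\cH u)\int F_\alpha.
\]
Consider this identity on $\{L=l\}$, with $\alpha=a(y_l)$. The first term vanishes, because either $\chi(s_l)=0$ or $v\equiv1$. The third equals $2^{l-1}\Delta(y_l)\ge V$. The other two are together bounded by
\[
u\,|\cH\chi(s_l)|+\one_{\{u\ne0\}}|\cH u|.
\]
The integral of this function is at most $\|\chi-1\|_2+|\{u\neq0\}|^{1/2}\|u\|_2=2$. Let $\cR$ be the sum of these functions over $l$.
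\end{proof}

Next suppose that for each $j$ in a finite set $\cJ$ we have a tower on a torus $X_j$, with strength $K_j$ and height $m_j$. We mark all its data by the index $j$. Let $X$ be the product of the $X_j$, written in \emph{decreasing} order of $j$. Put $B=\prod_jB_j$ and $b(x)=(b_j(x_j))_j$. For $\beta\in B$ define
\[
E_{j,\beta}=\{x:\ b_i(x_i)=\beta_i\text{ for all }i>j\}.
\]
Given weights $\mu_j>0$ and constants $c_{j,\beta}\in[\frac14,1]$, the \emph{multi-tower} is the family
\begin{equation}\label{G}
G_\beta(x)=\sum_{j\in\cJ}c_{j,\beta}\,\mu_j\,\one_{E_{j,\beta}}(x)\,\rho_j(x_j)F_{j,\beta_j}(x_j),\qquad\beta\in B.
\end{equation}

\begin{lem}\label{multi}
Suppose that $\mu_jK_j2^{m_j}\le1$ for all $j$, and put $\Sigma=\sum_j\mu_jK_jm_j$. Then $\cH G_{b(x)}(x)\ge\Sigma/64$ outside a set of measure at most $16/\Sigma+192/\min_jK_j$.
\end{lem}

\begin{proof}
For fixed $j$, the distinct sets $E=E_{j,\beta}$ partition $X$ and depend only on variables that precede $X_j$. By \eqref{prod},
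\[
\cH(\one_E\,\rho_jF_{j,\beta_j})=\one_E\,\cH(\rho_jF_{j,\beta_j})+(\cH\one_E)\int\rho_jF_{j,\beta_j}.
\]
The last integral has modulus at most $1$. Put $\cR_j'=\sum_E\one_E|\cH\one_E|$. The Cauchy--Schwarz inequality gives $\int\cR_j'\le\sum_E|E|=1$. Since $x\in E_{j,b(x)}$, Lemma \ref{tower} yields
\[
\cH G_{b(x)}(x)\ge\frac14\sum_j\mu_jV_j-\sum_j\mu_j(\cR_j+\cR_j').
\]
The variables $\mu_jV_j$ are independent and take values in $[0,1]$. Their sum therefore has variance at most its mean, and the mean is at least $\Sigma/4$. By Chebyshev's inequality the sum is at least $\Sigma/8$ outside a set of measure $16/\Sigma$.

The second sum has integral at most $3\sum_j\mu_jm_j\le3\Sigma/\min K_j$. So it is at most $\Sigma/64$ outside a set of measure $192/\min K_j$.
\end{proof}

\section{Construction of the input functions}\label{input}

This section proves Proposition \ref{key}. We may increase $j_0$ whenever necessary.

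\subsection{The parameters}
Put $\theta_j=\min(2^{pj}\mu_j^*,\frac12)$, so that $\sum\eta_p(\theta_j)=\infty$. Discard the indices with $\theta_j<j^{-2}$, whose total contribution is finite. For the remaining ones let
\[
\mu_j=2^{-pj}\theta_j\le\mu_j^*,\qquad m_j=\lfloor\log(1/\theta_j)\rfloor\in[1,2\log j].
\]
Then $\sum\theta_jm_j^p=\infty$, $\mu_j2^{m_j}\le1$, and $\sum_{j\ge j_0}\mu_j\le1$. We shall choose seeds with
\begin{equation}\label{K}
2^{pj}m_j^{p-1}\lesssim K_j\le2^{pj}.
\end{equation}
The hypothesis of Lemma \ref{multi} then holds, and $\Sigma\gtrsim\sum_{j\in\cJ}\theta_jm_j^p$. Hence, by choosing first $j_0$ and then $\cJ$, we can make $\min K_j$ and $\Sigma$ as large as we wish.

In each case we construct a torus $Z$, positive frequencies $\nu(\beta)$, and functions $\Phi_j$ on $X\times Z$ with
\begin{equation}\label{Phi}
0\le\Phi_j\le\Theta_{j-1},\qquad\int\Phi_j=\mu_j.
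\end{equation}
The Fourier coefficient of $\Phi_j(x,\cdot)$ at $\nu(\beta)$ will be the $j$th term of \eqref{G}.

\subsection{The case $p=1$}\label{lac}
Use Lemma \ref{seed1} with $N=2^{j-3}$. Then \eqref{K} holds, and $\#B_j\le2^{2^{j-2}}$ for large $j$. Take $Z=\T^B$, let $\nu(\beta)$ be the unit vector with index $\beta$, and define the Riesz products
\begin{equation}\label{riesz}
\Phi_j(x,z)=\mu_j\rho_j(x_j)\prod_{\beta\in B}\Big(1+\one_{E_{j,\beta}}(x)F_{j,\beta_j}(x_j)\cos2\pi z_\beta\Big).
\end{equation}
They have the required coefficients, with $c_{j,\beta}=\frac12$. For fixed $x$, at most $\prod_{i\le j}\#B_i\le2^{2^{j-1}}$ factors differ from $1$. Since $\mu_j\rho_j\le1$, we obtain \eqref{Phi}.

\subsection{The case $p=\frac12$}
Use Lemma \ref{seed2} with $R_j=\lfloor(2^{j-4}/m_j)^{1/2}\rfloor$. Again \eqref{K} holds. Let $Z_j=(\T^{R_j})^{m_j}$ and $Z=\prod_jZ_j$.

For a label $(l,\alpha)\in B_j$, let $\nu_j(l,\alpha)$ have $\nu(\alpha)$ in the $l$th block and zeros elsewhere. Put $\nu(\beta)=(\nu_j(\beta_j))_j$. The measure $\sigma_{x_j}=\bigotimes_l\sigma_{y_l}$ on $Z_j$ satisfies
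\[
\widehat{\sigma_{x_j}}(\nu_j(\beta_j))=F_{j,\beta_j}(x_j).
\]
Let $P_j$ be the product of the Fej\'er kernels of order $4^{R_j}$ in the variables of $Z_j$. Then
\[
\|P_j\|_\infty=4^{R_j^2m_j}\le2^{2^{j-3}},\qquad\widehat{P_j}(\nu_j(\beta_j))\ge1-R_j2^{-R_j}.
\]
Define
\[
\Phi_j(x,z)=\mu_j\rho_j(x_j)\Big(1+\cos2\pi\sum_{i>j}\nu_i(b_i(x_i))\cdot z_i\Big)(\sigma_{x_j}*P_j)(z_j)\prod_{i<j}P_i(z_i).
\]
The factor containing the cosine is omitted for the largest $j$.

The factors involve disjoint groups of the variables $z$. Each $\nu_i$ is injective and takes nonzero values with nonnegative entries. So the cosine factor contributes $\frac12\one_{E_{j,\beta}}(x)$ to the coefficient at $\nu(\beta)$. We obtain the $j$th term of \eqref{G}, with
\[
1\ge c_{j,\beta}\ge\frac12\prod_{i\le j}(1-R_i2^{-R_i})\ge\frac14
\]
for large $j_0$. Also $\Phi_j\le2\cdot2^{2^{j-2}}\le\Theta_{j-1}$, so \eqref{Phi} holds.

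\subsection{Return to the circle}
Apply Lemmas \ref{cut} and \ref{multi} to $\Phi=\sum_j\Phi_j$. Choose $\delta$ small, and then $\min K_j$ and $\Sigma$ large. We get
\[
\max_\beta|\bS_{(0,\nu(\beta))}\Phi|>2M
\]
outside a set of measure $\eps/2$.

Replace the $\Phi_j$ by their Fej\'er means of a large order in all variables. This preserves \eqref{Phi}. By convergence in $L^2$, the maximum still exceeds $M$ outside a set of measure less than $\eps$. Now apply Lemma \ref{transfer}, with a box that also contains every $(0,\nu(\beta))$, and put $h_j(t)=\Phi_j(\tau+t\Lambda)$.

It remains to cut at terms of the given sequence. If $p=1$, each index $N=(0,\nu(\beta))\cdot\Lambda$ is one of the $\Lambda_i$, and all the $\Lambda_i$ can be chosen from $\{n_k\}$. If $p=\frac12$, replace $h_j(t)$ by $h_j(qt)$ for a large integer $q$. Each of the finitely many intervals $[qN,q(N+1))$ contains some $n_k$, and $S_{n_k}=S_{qN}$ on functions with spectrum in $q\Z$. This proves Proposition \ref{key}.\qed

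\section{Removing the exceptional set}\label{except}

For a real $f\in L^1$ with mean $\bar f$, let $\cK(f)$ be the set of real $g\in L^1$ such that
\[
\int g=\bar f,\qquad\int(g-\lambda)_+\le\int(f-\lambda)_+\quad\text{for all }\lambda\in\R.
\]
This set is convex and weakly compact, and the rearrangements of $f$ form a weakly dense $G_\delta$ subset of it (see the Appendix). By Jensen's inequality it is stable under Fej\'er means.

\begin{prop}\label{every}
Let $p$ and $\{n_k\}$ be as in Proposition \ref{key}. Let $f\in L^1$ be real with $\cE_p(f)=\infty$. Then some rearrangement $g$ of $f$ has $S^*g(t)=\infty$ for all $t$.
\end{prop}

\begin{proof}
By subadditivity, and after changing the sign of $f$ if necessary, we may assume that $\cE_p(f_+)=\infty$. In particular $f$ is unbounded above. Put
\[
\cO_M=\{g\in\cK(f):\ S^*g(t)>M\text{ for all }t\}.
\]

\emph{Step 1: an element of $\cK(f)$ that works on most of the circle.}
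Let $h=\sum h_j$ come from Proposition \ref{key}, with $\mu_j^*=\mu_j(f_+)$ and $\Theta_{j_0}\ge4\|f\|_1$. Put $c=\bar f-\frac14\int h$ and $g=c+\frac14h$. We claim that $g\in\cK(f)$.

If $\lambda\le c$, then $\int(g-\lambda)_+=\bar f-\lambda\le\int(f-\lambda)_+$. If $\lambda>c$, put $s=4(\lambda-c)$. The $h_j$ with $\Theta_j\le s$ add up to at most $s$. Hence
\[
\int(g-\lambda)_+=\frac14\int(h-s)_+\le\frac14\sum_{j\in\cJ,\ \Theta_j>s}\mu_j(f_+).
\]
For the indices in this sum, $\Theta_j>4(\lambda-c)$ and $\Theta_j\ge4c$, so $\Theta_j>2\lambda$. Thus $f-\lambda\ge f/2$ on $\{f\ge\Theta_j\}$, and the claim follows.

The constant $c$ is bounded in terms of $\|f\|_1$. So for all $M$ and $\eps$ there is a polynomial $g\in\cK(f)$ for which the compact set
\[
\Omega=\{t:\ |S_{n_k}g(t)+\bar f|\le2M\text{ for all }k\}
\]
has measure less than $\eps$. Fix $k_0$ with $n_{k_0}\ge\deg g$.

\emph{Step 2: $\cO_M$ is not empty.}
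Let $\delta=\frac16\int(f-\bar f)_+>0$, and fix an integer $D$ with $\delta(D/3-2)>4M$. We take $\eps<\frac14$ small in terms of $f$, $M$ and $D$. Choose a trigonometric polynomial $\phi$ with $0\le\phi\le2$, $\phi\ge1$ on $\Omega$, and $0<s:=\int\phi<2\eps$.

The function $\Psi=\ln(1+(\phi+iH\phi)/s)$ extends analytically past the closed unit disc, with value $\ln2$ at the origin. Also $|\operatorname{Im}\Psi|<\pi/2$, and $\operatorname{Re}\Psi\ge\ln(1/s)$ on $\Omega$. A Fej\'er mean $Q$ of $\frac12\operatorname{Im}\Psi$ of large order therefore satisfies
\[
|Q|\le1,\qquad\int Q=0,\qquad|HQ|\ge\frac13\ln\frac1{2s}\ \text{ on }\Omega.
\]
Pick a term $n>n_{k_0}+\deg Q+\deg\phi$ of the sequence, and set
\[
q_1=Q(t)\sin2\pi nt,\qquad q_2=\phi(t)\big(\kappa_D(2nt-\tfrac12)-1\big),\qquad q=\delta(q_1+q_2).
\]
Then $S_{n_k}q=0$ for $k\le k_0$, and $S_nq=\frac\delta2(Q\sin2\pi nt-HQ\cos2\pi nt)$.

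Let $t\in\Omega$. If $2nt-\frac12$ is within $1/(2D)$ of an integer, the Fej\'er kernel there is at least $D/3$, so $q(t)>4M$. Otherwise $|\cos2\pi nt|\ge1/D$, and $|S_nq(t)|>4M$ provided $\eps$ is small. In both cases $\sup_{k>k_0}|S_{n_k}q(t)|>4M$.

We check that $\bar f+q\in\cK(f)$. We have $\int q=0$, $-3\delta\le q\le(2D+1)\delta$ and $\|q_2\|_1\le2s$. The required inequality is trivial unless $-3\delta\le\lambda-\bar f\le(2D+1)\delta$. If $-3\delta\le\lambda-\bar f\le\delta$, then
\[
\int(\bar f+q-\lambda)_+\le4\delta+2s\delta\le5\delta\le\int(f-\lambda)_+.
\]
In the remaining range the left side is at most $2s\delta$. For small $\eps$ this is less than the positive number $\int(f-\bar f-(2D+1)\delta)_+$, which suffices.

Thus $\frac12(g+\bar f+q)\in\cK(f)$. Off $\Omega$, one of its partial sums with $k\le k_0$ exceeds $M$ in modulus. On $\Omega$, one with $k>k_0$ does. So this function lies in $\cO_M$.

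\emph{Step 3: category.}
By compactness of $\T$, finitely many partial sums witness that a given function lies in $\cO_M$. Hence $\cO_M$ is weakly open in $\cK(f)$.

Let $g_1\in\cK(f)$ be a polynomial and let $0<r<1$. If $g_2\in\cO_{M'}$ with $rM'>M+\|S^*g_1\|_\infty$, then $(1-r)g_1+rg_2\in\cO_M$. This function is within $2r\|f\|_1$ of $g_1$ in $L^1$. So $\cO_M$ is dense. By Baire's theorem, $\bigcap_{M\in\mathbb N}\cO_M$ contains a rearrangement of $f$.
\end{proof}

\section{Proofs of Main Theorems 1 and 2 and of the corollaries}\label{proofs}

\subsection{Main Theorem \ref{M1}}
Part ii) is Proposition \ref{every} with $p=1$. For part i), let $f_j=f\one_{\{T_j\le|f|<T_{j+1}\}}$ for $j\ge1$, and let $f_0=f\one_{\{|f|<T_1\}}$. Write $\mu_j=\|f_j\|_1$ and omit the zero terms. By \eqref{lie},
\[
\|S^*f_j\|_{1,\infty}\lesssim\gamma_j:=\mu_j\log\log(10+T_{j+1}/\mu_j).
\]
If $\mu_j\ge1/T_{j+1}$, then $\gamma_j\lesssim2^j\mu_j$. Otherwise $\gamma_j\lesssim\mu_j^{1/2}\le2^{-j}$. Hence $\sum\eta_1(\gamma_j)<\infty$.

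Integrating the weak type bound gives $\int\min(1,S^*f_j)\lesssim\eta_1(\gamma_j)$. Therefore $\sum_jS^*f_j<\infty$ almost everywhere. Each $f_j$ is bounded, so $S_{n_k}f_j\to f_j$ almost everywhere. Dominated convergence in $j$ finishes the proof.\qed

\subsection{Corollary \ref{C1}}
Suppose that $\cE_1(f)<\infty$, and list the $\gamma_j$ in decreasing order. The $k$th of them is $O(1/k)$, so multiplying it by $1+\log k$ still gives a convergent series. Thus $f\in\cW$.

For real $g$ we have $S^*g\le C_{lac}g+\|g\|_1$, by the formula for the Dirichlet kernel. If $f\in Z$ and $\cE_1(f)=\infty$, then Main Theorem \ref{M1} applied to $|f|$ gives $g\in Z$ for which both c) and d) fail. Taking $Z=\cW$ and using Theorem A, we get $\cW=\{\cE_1<\infty\}$. It follows that c) and d) each imply a).

Conversely, a) implies d) by Main Theorem \ref{M1}. It also implies b), and hence c), by the closed graph theorem and Theorem A.\qed

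\subsection{Main Theorem \ref{M2}}
The first assertion is Proposition \ref{every} with $p=\frac12$. For the second we use the following lemma.

\begin{lem}\label{class}
Let $\psi$ be positive and nondecreasing, and put $\omega_j=2^{-pj}\psi(\Theta_j)$. Suppose that $\sum_j2^{-(C\omega_j)^{1/p}}=\infty$ for every $C>0$. Then there is $f\ge0$ in $L\psi(L)$ with $\cE_p(f)=\infty$. If $\varphi(t)=t\psi(1/t)$ is concave and nondecreasing, then also $f\in\Lambda_\varphi$.
\end{lem}

\begin{proof}
We first find $\theta_j\in[0,\frac12]$ with $\sum\theta_j\omega_{j+1}<\infty$ and $\sum\eta_p(\theta_j)=\infty$. If $\omega_{j+1}$ has a bounded subsequence, put $\theta_j=1/(k\log^{1+p}k)$ at its $k$th term, for $k\ge2$, and put $\theta_j=0$ elsewhere.

Otherwise $\omega_j\to\infty$. Choose successive finite blocks of indices so that, on the $k$th block,
\[
\theta_j=2^{-(k\omega_{j+1})^{1/p}}\le\tfrac12,\qquad k^{-2}\le\sum\theta_j\omega_{j+1}\le2k^{-2}.
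\]
This is possible because the terms tend to zero and their series diverges. Put $\theta_j=0$ outside the blocks. On the $k$th block $\eta_p(\theta_j)\ge k\theta_j\omega_{j+1}$, so $\sum\eta_p(\theta_j)=\infty$.

Replace $\theta_j$ by zero whenever $\theta_j<j^{-2}$. Take disjoint sets $E_j$ with $|E_j|=1/\Theta_{j+1}$, and let
\[
f=\sum_j2^{-pj}\theta_j\Theta_{j+1}\one_{E_j}.
\]
For large $j$ we have $2^{pj}\mu_j(f)=\theta_j$. Both $\int f\psi(f)$ and $\|f\|_{\Lambda_\varphi}$ are at most $2\sum\theta_j\omega_{j+1}$.
\end{proof}

If $p=\frac12$ and $\psi(u)=o(\sqrt{\log u\log\log\log u})$, then $\omega_j^2=o(\log j)$. So the lemma applies, and Main Theorem \ref{M2} follows.\qed

\subsection{Corollary \ref{C2}}
Here $p=1$, and we write $\theta_j=2^j\mu_j(f)$.

\emph{Parts i) and ii).} Necessity follows from Lemma \ref{class} and Corollary \ref{C1}. For sufficiency we first show that $\sum\theta_j\omega_{j-1}<\infty$. This is immediate for $f\in L\psi(L)$. Let $f\in\Lambda_\varphi$ have distribution function $d_f$. For large $j$ and $\lambda\ge T_j/2$ we have $d_f(\lambda)\le1/T_{j-1}$. Therefore
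\[
\mu_j(f)\psi(T_{j-1})\le2\psi(T_{j-1})\int_{T_j/2}^{T_{j+1}}d_f(\lambda)\,d\lambda\le2\int_{T_j/2}^{T_{j+1}}\varphi(d_f(\lambda))\,d\lambda,
\]
and the right side is summable in $j$.

Comparing $\theta$ with $2^{-s}$ gives $\eta_1(\theta)\lesssim\theta(s+2)+2^{-s/2}$ for $s\ge0$. Take $\theta=\theta_j$ and $s=2C\omega_{j-1}$. Since \eqref{crit} forces $\omega_j\to\infty$, we obtain $\cE_1(f)<\infty$.

\emph{Part iii).} The largest of the spaces in question is the Marcinkiewicz space, defined by $\int_0^tf^*\lesssim1/\psi(1/t)$. Its elements satisfy $\theta_j\lesssim1/\omega_{j-1}$. This proves sufficiency.

If $\psi$ is bounded, this space is $L^1$ and both conditions fail. Otherwise let $f$ be the derivative of the least concave majorant of $1/\psi(1/t)$. It belongs to the space. Integrating it over $(0,1/T_{j+1})$ gives
\[
\frac1{2\omega_{j+1}}\le\frac{2^jT_j}{T_{j+1}}+\sum_{u\ge0}2^{-u}\theta_{j+u}.
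\]
Since $\eta_1$ is subadditive and $\sum_u\eta_1(2^{-u}\theta)\lesssim\eta_1(\theta)$, we get $\sum\eta_1(1/\omega_j)\lesssim1+\cE_1(f)$. This proves necessity.

\emph{Part iv).} Let $\varphi$ satisfy \eqref{crit}, and choose $j_1<j_2<\cdots$ with $\omega_{j_k}\ge k^2$. The function
\[
\varphi_1(t)=\inf_kk2^{j_k}\max(t,1/T_{j_k})
\]
is quasi-concave. Its sequence $\omega'_j$ satisfies $\omega'_{j_k}\le k$, and
\[
\omega_j'\ge\min\big(k2^{j_k-j},\,2^{-j}T_j/T_{j-1}\big)\qquad(j_{k-1}<j\le j_k).
\]
Hence $\sum2^{-\omega_j'}<\infty$. The least concave majorant of $\min(\varphi,\varphi_1)$ therefore satisfies \eqref{crit}. It is at most $\varphi$, and it is $o(\varphi)$ along the points $1/T_{j_k}$. So its Lorentz space is strictly larger than $\Lambda_\varphi$.\qed

\section{Proof of Main Theorem 3}\label{growth}

Here we use a different kind of tower. Its mass stays uniform, and on a small set the contributions of all $m$ copies of the seed add up. Many independent trials then cover most of the circle.

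\subsection{One trial}
Take the seed of Lemma \ref{seed2}, and work on $(Y\times\T)^m$ as in Section \ref{towers}. Let $I=[0,\frac12)$. For $\beta=(\alpha_1,\dots,\alpha_m)\in A^m$ define $G^{(m+1)}=1$,
\[
G^{(l)}=F_{\alpha_l}(y_l)\Big(1+\one_I(s_l)\big(G^{(l+1)}-1\big)\Big),\qquad G_\beta=G^{(1)}.
\]
Then $G_\beta(x)$ is the Fourier coefficient at $\nu(\beta)=(\nu(\alpha_l))_l$ of a probability measure $\sigma_x$ on $(\T^R)^m$. Namely, $\sigma_x$ is the product whose $l$th factor is $\sigma_{y_l}$ if $s_1,\dots,s_{l-1}\in I$, and $\delta_0$ otherwise. Put $b(x)=(a(y_l))_l$.

\begin{lem}\label{trial}
We have $\cH G_{b(x)}(x)\ge mR/512$ on a set of measure at least $8^{-m}$.
\end{lem}

\begin{proof}
By downward induction, $q_l=\int G^{(l)}$ lies in $[0,1]$. By \eqref{prod},
\[
\cH G^{(l)}=\frac{1+q_{l+1}}2\,\cH F_{\alpha_l}+F_{\alpha_l}\Big(\one_I(s_l)\,\cH G^{(l+1)}+(q_{l+1}-1)H\one_I(s_l)\Big).
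\]
The function $H\one_I(s)=\pi^{-1}\ln|\tan\pi s|$ is negative on $(0,\frac14)$. If $s_l\in(0,\frac14)$ and $\alpha_l=a(y_l)$, then $F_{\alpha_l}(y_l)=1$, and so
\[
\cH G^{(l)}\ge\tfrac12\Delta(y_l)+\cH G^{(l+1)}.
\]
The set where $s_l\in(0,\frac14)$ and $\Delta(y_l)\ge R/256$ for every $l$ has measure at least $8^{-m}$.
\end{proof}

\subsection{Smoothing at a controlled degree}
\begin{lem}\label{smooth}
Let $\kappa$ denote convolution with $\kappa_D$, where $D=(dP)^4$. There is $\cR\ge0$ on $\T^d$, with $\int\cR\le C$, such that
\[
|\cH(\kappa^{\otimes d}G)-\cH G|\le\cR
\]
for every $G$ with $|G|\le1$ that is constant on the cubes of the grid of side $1/P$.
\end{lem}

\begin{proof}
For an operator $A$ on the circle put $A^\sharp=\sum_I|A\one_I|$, where $I$ runs over the $P$ arcs of the grid. Then
\[
|(A_1\otimes\dots\otimes A_d)G(x)|\le\prod_iA_i^\sharp(x_i).
\]
We have $A^\sharp=1$ when $A$ is $\kappa$, the identity, or the mean $\mathbb E$. Also $\|H^\sharp\|_1\le P$. Parseval's identity gives $\|\kappa\one_I-\one_I\|_2\lesssim D^{-1/2}$. Hence $\|A^\sharp\|_1\lesssim PD^{-1/2}$ for $A=\kappa-\mathrm{Id}$ and for $A=H(\kappa-\mathrm{Id})$.

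Now $\cH=\sum_k\mathrm{Id}^{\otimes(k-1)}\otimes H\otimes\mathbb E^{\otimes(d-k)}$. Telescoping writes $\cH\kappa^{\otimes d}-\cH$ as a sum of at most $d^2$ tensor products. Each has one of the two small factors above and at most one factor $H$, and its other factors have $A^\sharp=1$. The resulting majorant has integral $O(d^2P^2D^{-1/2})=O(1)$.
\end{proof}

\subsection{Independent trials}
Let $m$ be large and $J=16^m$. For each integer $i\in(2J,3J]$ take a trial with $R=2^i$. It has a torus $X_i$ and measures $\sigma_{x_i}$ on $Z_i=(\T^{2^i})^m$. Put $X=\prod X_i$ and $Z=\prod Z_i$, in increasing order of $i$, and let $\sigma_x=\bigotimes_i\sigma_{x_i}$.

Call $i$ successful at $x$ if the inequality of Lemma \ref{trial} holds at $x_i$. By independence, some $i$ is successful outside a set of measure
\[
(1-8^{-m})^J\le\exp(-2^m).
\]
Let $i(x)$ be the first successful index, or $3J$ if there is none. Let $\nu(x)$ be the frequency $\nu(b(x_{i(x)}))$ of that trial, extended by zeros in the other blocks of $Z$.

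The dimension $d$ of $X$ is at most $4m8^J$. The map $x\mapsto\sigma_x$ is constant on the grid of side $1/P$, where $P=2\cdot8^J$. Smooth $\sigma_x$ by Fej\'er kernels, of order $(dP)^4$ in each variable of $X$ and of order $4^{2^i}$ in each variable of $Z_i$. The result is a polynomial $\Phi\ge0$ with integral $1$.

The smoothing in $Z$ multiplies the relevant coefficients by factors that are at least $1-m2^i2^{-2^i}\ge\frac12$. The error $\cR$ of Lemma \ref{smooth} is at most $2^J$ outside a set of measure $C2^{-J}$. So for fixed $\delta$ and large $m$, Lemma \ref{cut} gives
\begin{equation}\label{big}
|\bS_{(0,\nu(x))}\Phi(x,z)|\gtrsim\delta\,m2^{i(x)}
\end{equation}
outside a set of measure $C\delta$.

Apply Lemma \ref{transfer} with $\Lambda_1=1$ and $\Lambda_{k+1}=(2D_k+1)\Lambda_k$, where $D_k$ is the order used in the $k$th variable. A frequency from trial $i$ becomes an integer $n\ge2^d$ with
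\[
\log n\lesssim d\log(dP)+\sum_{l\le i}m4^l\lesssim mJ8^J+m4^i\lesssim m4^i.
\]
The last step uses $i>2J$. It follows that $\log\log\log n\lesssim\log J=4m$, and so
\[
\sqrt{\log n\log\log\log n}\lesssim m2^i.
\]
By \eqref{big}, we have found a polynomial $h\ge0$ with $\int h=1$ and the following property. Outside a set of measure $C\delta$, each $t$ has an $n\ge m$ with
\begin{equation}\label{lil}
|S_nh(t)|\gtrsim\delta\sqrt{\log n\log\log\log n}.
\end{equation}

\subsection{Conclusion}
We may assume that $\psi\ge1$. In the complete metric space $\{f\in L^1:f\ge0,\ \int f=1\}$ consider the open sets
\[
\Big\{f:\ \Big|\Big\{\sup_{n\ge M}|S_nf|/\psi(n)>M\Big\}\Big|>1-1/M\Big\},\qquad M\in\mathbb N.
\]
Let $g$ be a polynomial in this space and let $0<r<1$. By \eqref{lil}, the $M$th set contains $(1-r)g+rh$ if we first take $\delta$ small and then $m$ large. So these sets are dense. Any $f$ in their intersection satisfies the theorem.\qed

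\section{The Walsh system}\label{walsh}

Let $w_n$ be the Walsh--Paley functions, and let $S_n^Wf=\sum_{k<n}\langle f,w_k\rangle w_k$. Here the choice of the sequence matters. The sequences along which every integrable function has almost everywhere convergent sums are characterized in \cite{WXY}. Divergence below $L\log\log L$ is studied in \cite{GO}.

\begin{thm}
Part i) of Main Theorem \ref{M1} holds for the Walsh system. Let $n_k=1+4+\dots+4^k$, and let $f\in L^1$ be real with $\cE_1(f)=\infty$. Then some rearrangement $g$ of $f$ has $\sup_k|S^W_{n_k}g|=\infty$ almost everywhere.
\end{thm}

\begin{proof}
Inequality \eqref{lie} holds for lacunary Walsh sums \cite{DL,DP}, so the first claim is proved as before.

For the second, replace tori by groups $\{0,1\}^{2d}$. Let $\mathbb E_l$ be the conditional expectation on the first $l$ digits, and put $\cH=\sum_{i<d}(\mathbb E_{2i+1}-\mathbb E_{2i})$. This is an $L^2$ contraction that annihilates constants and satisfies \eqref{prod}. Let each variable $s_l$ consist of two digits, and let $\chi$ be twice the indicator that the first is zero. Section \ref{towers} then holds word for word.

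On $Y=\{0,1\}^{2N}$ the operator $\cH$ is convolution with a kernel $\mathcal D$. For $i<N$, consider the set where exactly the first $2i$ digits vanish before the first $1$. It has measure $4^{-i}/2$, and on it $|\mathcal D|=4^i-\sum_{l<i}4^l\ge\frac234^i$. Hence $\|\mathcal D\|_1\ge N/3$. So $A=Y$, $a(y)=y$ and $F_\alpha(y)=\operatorname{sgn}\mathcal D(y+\alpha)$ form a seed of strength $N/3$. We use it in Section \ref{lac} with $N=2^{j-4}$.

Identify $X$ with the first $2d$ binary digits of $t\in[0,1)$. In \eqref{riesz} replace $\cos2\pi z_\beta$ by $w_{n_{k(\beta)}}(t)$, with distinct $k(\beta)\ge d$. These are independent fair signs, independent of $X$. We obtain functions $h_j$ satisfying \eqref{Phi}. Their sum $h$ has $\mathbb E_{2d}(w_nh)=G_\beta$ for $n=n_{k(\beta)}$, with $c_{j,\beta}=1$. The standard formula for Walsh sums (see \cite[Section 2]{WXY}) gives
\[
w_nS_n^Wh=\cH G_\beta+\sum_{d\le i\le k(\beta)}(\mathbb E_{2i+1}-\mathbb E_{2i})(w_nh).
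\]
Take $\beta=b(x)$, which is constant on dyadic intervals of length $4^{-d}$. Apply Burkholder's weak type inequality for martingale transforms \cite{Bu} on each such interval. It shows that the last sum exceeds $\lambda$ in modulus on a set of measure at most $C\|h\|_1/\lambda$. Lemma \ref{multi} now gives the Walsh form of Proposition \ref{key}.

Finally, repeat Steps 1 and 3 of Proposition \ref{every}. Use dyadic conditional expectations in place of Fej\'er means, and use the open sets
\[
\Big\{g\in\cK(f):\ \Big|\Big\{\sup_k|S^W_{n_k}g|>M\Big\}\Big|>1-1/M\Big\}.\qedhere
\]
\end{proof}

Take in this construction $\theta_j=1/r$ for $r/2<j\le r$, and put $f_r=1+h$. Then $\Sigma\approx\log r$, so $\|\sup_k|S^W_{n_k}f_r|\|_{1,\infty}\gtrsim\log r$ for large $r$. Concavity gives $\|h_j\|_{\Lambda_\varphi}\le T_{j-1}\varphi(\mu_j/T_{j-1})$. Hence $\|f_r\|_{L\log\log L}\approx1$ and $\|f_r\|_{\Lambda_{\varphi_0}}\lesssim\log r$. The upper bound of \cite{DP} shows that the last norm is in fact comparable to $\log r$. This is the Walsh analogue of \cite[Main Theorem 1]{L2}, which was asked for in Open Problem II there.

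\section{Final remarks}

1) The lacunary criterion is exact, but the problem for the full sequence remains open. Main Theorem \ref{M2} and \cite{OA} place its threshold between $L\sqrt{\log L\log\log\log L}$ and $L\log L$. We do not know whether $\cE_{1/2}(f)<\infty$ implies almost everywhere convergence. If it does, Main Theorem \ref{M2} is exact in the same sense as Main Theorem \ref{M1}.

2) Main Theorem \ref{M3} is an almost everywhere statement, which is the form needed for Conjecture 2. The slower growth in \cite{Ga} is obtained at every point.

\section*{Appendix}

We use the following facts from \cite[Chapter 2]{BS}. For concave nondecreasing $\varphi$ with $\varphi(0)=0$, the Lorentz norm is $\|f\|_{\Lambda_\varphi}=\int_0^\infty\varphi(d_f(\lambda))\,d\lambda$. A quasi-concave function is within a factor $2$ of its least concave majorant. The largest r.i.\ Banach space with fundamental function $\varphi$ has norm $\sup_tt^{-1}\varphi(t)\int_0^tf^*$.

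The properties of $\cK(f)$ used in Section \ref{except} are classical and go back to Ryff \cite{Ry}. We recall the argument. The set $\cK(f)$ is convex, closed and uniformly integrable, and hence weakly compact.

Let $g_1$ and $g_2$ be rearrangements of $f$. On each interval $I$ of a fine partition, put compressed copies of $g_1|_I$ and $g_2|_I$ on the two halves of $I$. This gives rearrangements of $f$ that converge weakly to $(g_1+g_2)/2$. So the weak closure of the set of rearrangements is convex. By the Hardy--Littlewood inequality and Hardy's lemma \cite[Chapter 2]{BS}, each continuous linear functional attains its maximum over $\cK(f)$ at a rearrangement. By the Hahn--Banach theorem, that closure is all of $\cK(f)$.

Finally, $g\mapsto\int(g-\lambda)_+$ is weakly lower semicontinuous. The rearrangements are exactly the $g\in\cK(f)$ with $\int(g-\lambda)_+>\int(f-\lambda)_+-1/k$ for all rational $\lambda$ and all $k\in\mathbb N$. They therefore form a $G_\delta$ set.

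\end{document}
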